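\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{example}[definition]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Nearly optimal simultaneous triangulation of real algebraic surfaces with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any number of real algebraic surfaces in three-space, of total degree $d$, are subcomplexes of one triangulation of the three-sphere with $O(d^3\log^6 d)$ curved tetrahedra. The surfaces may have arbitrary singularities and may meet in any way. The exponent $3$ is optimal, while projection and lifting gives the exponent $5$. The proof has two parts. First, we replace the usual linear projection by a random projection of degree $O(d)$, drawn from a distribution adapted to the surfaces. Only a nearly cubic number of its apparent crossings affect the subdivision. Second, we insert the singular curves into the resulting triangulation at the cost of one logarithmic factor.
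\end{abstract}

\section{Introduction}

Burr and Byrd \cite{BB}, building on Plantinga and Vegter \cite{PV}, gave a certified algorithm that replaces smooth, transverse plane curves by polygonal curves with the same joint topology. In the plane, the size of the smallest such description is well understood: curves of total degree $d$ need $\Theta(d^2)$ pieces in the worst case, whatever their singularities \cite{KS}. For surfaces in space, the known upper and lower bounds are far apart. The current paper determines the exponent for triangulations.

The problem is the following. Let $f_1,\dots,f_s\in\RR[x,y,z]$ be nonzero polynomials whose degrees sum to $d\ge2$. A \emph{simultaneous triangulation} is a homeomorphism from a finite simplicial complex onto $\RR^3\cup\{\infty\}$ such that $\infty$ is a vertex and every $f_i$ has constant sign on every other open simplex. It triangulates all semialgebraic sets defined by the $f_i$, and it records how they are nested, knotted and linked. In Theorem~\ref{thm:main}, we show that there is always a simultaneous triangulation with
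$$O(d^3\log^6 d)$$
tetrahedra. There are no further hypotheses, and the constant is absolute. Already for $d$ generic planes, $\Omega(d^3)$ tetrahedra are necessary.

There are two challenges. The first is that the silhouette of a surface has degree about $d^2$, so its projection to a plane can have about $d^4$ crossings, with $d$ sheets above each. We use a nonlinear projection, together with auxiliary surfaces that separate the two strands at almost all crossings. This handles a bounded number of generic surfaces. The second challenge is that a singular surface does not reduce directly to generic ones. A single singular line can carry about $d^2$ points at which the topology changes, and no polynomial of degree $O(d)$ has these points as isolated zeros, see Example~\ref{ex:line}. We therefore remove a tube around the whole singular curve. We then add the missing cross-sections of the tube by a separate argument, which needs control of how often the edges of the subdivision turn back along the tube.

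Our tetrahedra are curved. We do not prove that a nearly cubic number of \emph{flat} triangles suffices, and we do not bound the time needed to find the triangulation.

\subsection{Previous work}

The Betti numbers of the sign conditions of the $f_i$ sum to $O(d^3)$, see \cite{BPR}, but Betti numbers do not bound the size of a triangulation in dimension three. The published upper bounds that we know come from projection and lifting, as in \cite{AMT,BKS}, and are of order $d^5$ or more. Kerber and Sagraloff \cite{KS} asked how many simplices are needed for a complex isotopic to a real algebraic hypersurface. They settled the planar case and left tight bounds open from dimension three on. Their complexes are flat, so Theorem~\ref{thm:main} answers the curved form of their question in dimension three, up to logarithms. For surfaces of bounded degree, vertical decompositions of nearly cubic size are classical \cite{CEGS}, see also \cite{AES}. The constants in those results depend on the degree.

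Several ideas below are borrowed. Costantino and Thurston \cite{CT} measure the complexity of a three-manifold by the crossings of a generic map to the plane. The choice of our distribution is a variant of the theory of balanced embeddings \cite{KN,Z,PS}. Lemma~\ref{lem:donaldson} is a form of the estimated transversality of Donaldson and Auroux \cite{D,A}. The random deletion in Lemma~\ref{lem:sort} follows the analysis of randomized trapezoidal maps \cite{CS,S}.

\subsection{Outline}

Section~\ref{sec:background} collects the standard tools. In Section~\ref{sec:subdivision}, we subdivide space along three transverse surfaces and bound the size of the subdivision by a count of pairs of points. Section~\ref{sec:complexity} shows that this count can be made nearly cubic. Section~\ref{sec:singular} treats arbitrary surfaces and proves the main theorem. Section~\ref{sec:examples} contains examples and lower bounds.

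\section{Background}\label{sec:background}

Throughout, $C$ and $c$ denote positive absolute constants, which may change from line to line.

\subsection{Topological details}

We use the following form of the Oleinik--Petrovsky--Thom--Milnor bound \cite[Chapter 7]{BPR}. For $s$ polynomials of degree $O(k)$ on $\RR^3$ or $\RR\PP^3$, the Betti numbers of all sign conditions sum to $O(s^3k^3)$. The same bound holds for any set built from their zero sets by unions and intersections.

\begin{definition}
A \emph{cell structure} on a compact semialgebraic three-manifold $M$ consists of compact semialgebraic sets $K\supseteq L$, with $K\supseteq\partial M$, and finitely many \emph{nodes} in $L$, with the following properties. The nodes divide $L$ into open \emph{arcs}, the set $K\setminus L$ is a surface, and every component of $M\setminus K$ is homeomorphic to $\RR^3$. Along each arc, $K$ is locally a union of a constant positive number of half-planes, called the \emph{pages} of the arc. The \emph{size} is the number of nodes, arcs and pages, plus the sum of the Betti numbers of $K\setminus L$.
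\end{definition}

\begin{lemma}\label{lem:cells}
If $M$ has a cell structure of size $m$, then it has a triangulation with $O(m)$ tetrahedra in which $K$ and $L$ are subcomplexes.
\end{lemma}
\begin{proof}
Semialgebraic sets can be triangulated, so we may use regular neighborhoods \cite{RS}. Take a small cone neighborhood of each node and a thin tube around the rest of each arc. Outside the cones, cut $M$ along $K$ and along the boundaries of the tubes. Each piece is a sector of a tube or a compact manifold with interior $\RR^3$, so it is a ball. The cutting surfaces and the boundaries of the cones meet along $O(m)$ edges and circles, which divide them into surfaces of total Betti number $O(m)$. Hence they can be triangulated with $O(m)$ triangles. Cone each ball from an interior point and each node neighborhood from its node. Two barycentric subdivisions make the result simplicial.
\end{proof}

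\subsection{Polar curves}\label{sec:polar}

Let $f\in\RR[x,y,z]$ be squarefree and not a polynomial in one linear form. Let $\cV(f)\subseteq\CC^3$ be its zero set, and use generic real linear coordinates. The \emph{polar curve} $\Pi$ is the closure of $\{f_y=f_z=0,\ f_x\neq0\}$ in $\CC^3$. It is empty or a curve of degree at most $(\deg f)^2$, and it meets $\cV(f)$ in finitely many points. At each singular point $p$ of $\cV(f)$, the restriction of $f$ to the plane $x=x(p)$ has an isolated singularity, of the same multiplicity as $f$. The last claim holds because the planes contained in tangent cones at singular points form a family of dimension at most one.

\begin{lemma}[\cite{La,Le,T}]\label{lem:equising}
Let $p\notin\Pi$ be a singular point of $\cV(f)$. Near $p$, the singular locus is a smooth curve with coordinate $x$, and $\cV(f)$ satisfies the Whitney conditions along it. Hence $\cV(f)$ and its real part are topologically trivial along this curve.
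\end{lemma}

Indeed, near $p$, all critical points of $f$ on nearby planes $x=\text{const}$ have critical value $0$. By the non-splitting theorem \cite{La,Le}, each plane contains just one of them, so the Milnor number is constant. A family of plane curves with constant Milnor number is Whitney equisingular \cite{T}.

\subsection{Analytic details}

We normalize Fubini--Study forms so that the volume of a projective variety is its degree. Let $R$ be a Hermitian space, let $\Omega$ be the form on $\PP(R)$, and let $Y\subseteq\PP(R)$ be a variety of pure dimension $n$, with Chow form $c_Y$. Define $\log\|c_Y\|$ as the mean of $\log|c_Y|$ over $n+1$ independent complex Gaussian linear forms. This quantity differs from the logarithm of a norm by a bounded amount.

\begin{lemma}[\cite{Z}, see also \cite{PS}]\label{lem:chow}
For Hermitian $A$, the function $\tau\mapsto\log\|e^{\tau A}c_Y\|$ is convex, and its derivative at $0$ is $(n+1)\int_Y\langle Ay,y\rangle\,\Omega^n$, where points $y$ are represented by unit vectors.
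\end{lemma}

For a smooth map $E$ from an $n$-manifold to a real Grassmannian, $\vol(E)$ denotes the $n$-dimensional volume of its Pl\"ucker image, counted with multiplicity. The constants in the next lemma depend only on $n$, and not on the dimension of the ambient space.

\begin{lemma}\label{lem:rice}
Let $G,\zeta_1,\dots,\zeta_n$ be independent standard real Gaussian vectors.
\begin{enumerate}
\item If the subspaces $E(z)$ have dimension $n$, then $\mathbb E\,\#\{z:G\perp E(z)\}\le C_n\vol(E)$.
\item If the $E(z)$ are lines, then $\vol(E)=C'_n\,\mathbb E\,\#\{z:\zeta_1,\dots,\zeta_n\perp E(z)\}$, and almost surely all of these solutions are nondegenerate.
\end{enumerate}
\end{lemma}
\begin{proof}
The second statement is Crofton's formula together with Sard's theorem. For the first, apply the Kac--Rice formula \cite{AW} to the coordinates of $G$ in an orthonormal frame of $E(z)$. Given that they vanish, their derivative in a direction is a Gaussian vector whose mean square is the squared Pl\"ucker length of that direction. Hadamard's inequality then bounds the expected Jacobian.
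\end{proof}

\section{Subdividing along three transverse surfaces}\label{sec:subdivision}

Fix $k\ge3$. A tuple $\bq=(q_1,q_2,q_3,a,b)$ of forms of degree $k$ on $\PP^3$ is \emph{good} if the complex surfaces $S_i=\{q_i=0\}$ are smooth and meet transversely, and the restriction of
$$\xi=b\,da-a\,db$$
to $S_2$ has only nondegenerate zeros. Later, $S_2$ will contain the boundary of the tube, and $t=a/b$ will measure position along it. In this section, $\bq$ is good and real, and all sets are taken in $\RR\PP^3$.

\subsection{Edge points and vertices}

Let $g_0,\dots,g_3,h_1,\dots,h_J$ be generic real forms of degree $8k$. Let $P$ be the critical surface of $\Psi=[g_0:g_1:g_2:g_3]$. The \emph{sheets} are $S_1,S_2,S_3$, $P$ and the \emph{walls} $\{h_j=0\}$. Their union is denoted by $\Sigma$.

Our projection is $\pi=[g_0:g_1:g_2]$, which is defined away from finitely many \emph{base points}. Put
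$$(u,v,w)=(g_1,g_2,g_3)/g_0,\qquad H=\{g_0=0\},\qquad O=\{g_0=g_1=0\}.$$
A \emph{slice} is a level set of $u$ in $\RR\PP^3\setminus O$. This includes the slice $H\setminus O$, near which we exchange the roles of $g_0$ and $g_1$. An \emph{axis point} is a base point or a point of $O\cap\Sigma$.

\begin{definition}
An \emph{edge point} is a point that lies on two sheets, or is a critical point of the restriction of $\pi$ to a sheet. The set of edge points is denoted by $\Gamma$. An edge point is \emph{regular} if $du\ne0$ there and one of the following holds in its slice.
\begin{enumerate}
\item Exactly two sheets pass through it. They cut the slice in smooth transverse curves, and $dv\neq0$ on both curves.
\item Exactly one sheet passes through it. It cuts the slice in a smooth curve on which $v$ has a nondegenerate critical point. On the slice, either $dv\ne0$ or $v$ has a nondegenerate critical point.
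\end{enumerate}
The other edge points are called \emph{vertices}.
\end{definition}

Near a regular edge point, $\Gamma$ is a smooth curve with coordinate $u$. At most four half-branches of $\Sigma$ in the slice, and at most four half-branches of the fiber of $\pi$, leave the point. By the Morse lemma with parameters, this configuration is locally trivial along $\Gamma$.

\begin{lemma}\label{lem:codim}
In the bundle of $3$-jets of $(g_0,\dots,h_J)$, the jets at edge points lie in an algebraic set of codimension $2$, and the jets at vertices lie in an algebraic set of codimension $3$.
\end{lemma}
\begin{proof}
Changes of coordinates act transitively on jets of transverse surfaces. So, in computing codimensions, we may treat the equations of the $S_i$ as free.

Suppose that $du\wedge dv\ne0$, and use coordinates $(u,v,s)$. Then $P=\{w_s=0\}$, so the equations of all sheets have independent free $2$-jets. An edge point satisfies $\varphi=\psi=0$ or $\varphi=\varphi_s=0$ for such equations $\varphi,\psi$. It is regular unless a further sheet passes through it, or $\varphi_s\psi_s(\varphi_v\psi_s-\varphi_s\psi_v)=0$ in the first case, or $\varphi_v\varphi_{ss}=0$ in the second.

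The condition $du\wedge dv=0$ has codimension $2$ and puts the point on $P$. The condition $du=0$ has codimension $3$. If $du\ne0$, let $B$ be the Hessian of $v$ on the slice, and let $\eta=(w_2,-w_1)$ in coordinates on the slice. The linearized equation of $P$ in the slice is $B(\cdot,\eta)=0$. The point is regular unless a further sheet passes through it or $B(\eta,\eta)\det B=0$.
\end{proof}

Forms of degree $8k$ have independent $3$-jets at any three points. Counting dimensions, we may therefore assume the following \emph{general position}.
\begin{itemize}
\item The map $\Psi$ is defined everywhere. The sheets are smooth, and at most three pass through any point. The base points are not on $\Sigma$, and $O\cap\Gamma=\emptyset$.
\item There are finitely many vertices, axis points and points of $\Gamma\cap H$. Distinct vertices lie in distinct slices, and none lies in $H$.
\item No fiber of $\pi$ contains three edge points. A fiber that contains a vertex or lies in $H$ has at most one edge point.
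\end{itemize}
Each vertex, axis point or point of $\Gamma\cap H$ is defined using at most three walls. So there are $O(J^3k^3)$ of these points. The Betti numbers of $\Gamma$ and of the sheets also sum to $O(J^3k^3)$.

\subsection{Coincidences}

\begin{definition}\label{def:coincidence}
A \emph{coincidence} is a pair $(p,p')$ of distinct points of one of the following types.
\begin{enumerate}
\item Both are edge points, and $\pi(p)=\pi(p')$.
\item The point $p$ is a vertex, and $p'$ lies in the same slice. Either $p'$ is an edge point, or $p'\in S_2$ and $du\wedge\xi$ vanishes on $T_{p'}S_2$.
\item The point $p$ is a vertex, and $p'$ is an axis point.
\item The point $p$ is a regular edge point, $p'\in S_2\setminus\Gamma$, and $\pi(p)=\pi(p')$. The form $\xi$ vanishes on the line in $T_{p'}S_2$ that has the same image under $\pi$ as $T_p\Gamma$.
\end{enumerate}
A coincidence is \emph{adjacent} if $p$ and $p'$ lie in the closures of two components of $\RR\PP^3\setminus\Sigma$, possibly equal, whose closures meet. The number of adjacent coincidences is denoted by $\kappa$.
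\end{definition}

The conditions involving $\xi$ are not needed to build the subdivision. They count the points where its edges turn back with respect to $t$.

\subsection{Topological correctness}

A \emph{face} is a component of the complement of $\Sigma$ in a slice. A \emph{segment} is a component of the complement of $\Sigma$ in a fiber of $\pi$. Since $\Psi$ is a local diffeomorphism off $P$, the last affine coordinate is strictly monotone on a segment. Thus a segment is an open arc, and each of its ends is a base point or lies on $\Sigma$.

A \emph{cut} is a face that lies in $H$ or has a vertex in its closure. Let $K$ be the union of $\Sigma$, $O$, the cuts, and all segments with an end on $\Gamma$.

\begin{lemma}\label{lem:balls}
Removing the segments with an end on $\Gamma$ divides each face into \emph{trapezoids}, which $(v,w)$ maps homeomorphically onto sets $\{\alpha<v<\beta,\ \phi(v)<w<\psi(v)\}$ with continuous, possibly infinite, bounds. The set $K$ is closed, and every component of its complement is homeomorphic to $\RR^3$.
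\end{lemma}
\begin{proof}
A segment with no end on $\Gamma$ ends at base points or transversally on $\Sigma$. So it varies continuously with the fiber. A limit of segments is a point or a chain of segments. The links of the chain are joined at edge points, since near any other point of $\Sigma$ all nearby fibers cross $\Sigma$. Hence, in each face, the segments with no end on $\Gamma$ form a Hausdorff one-manifold with local coordinate $v$. This gives the trapezoids. As there are finitely many cuts, it also shows that $K$ is closed.

Let $T$ be a trapezoid in a face that is not a cut. It continues to trapezoids $T_u$ in nearby slices, and the bound $\beta(u)$ is lower semicontinuous. We claim that it is continuous, and may assume that $\beta$ is finite for $T$. The limit of the segments of $T$ as $v\to\beta$ contains an edge point $p$, since otherwise $T$ would extend further. This point is regular because the face is not a cut.

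Near $p$, the set $\Sigma$ and the fiber of $p$ divide the slice into sectors, and $T$ contains one of them. By local triviality, this sector continues to a sector at a nearby edge point $p(u)$, and the new sector meets $T_u$. It is connected and disjoint from $\Sigma$. If $\beta(u)>v(p(u))$, then it lies in $T_u$, and $p(u)$ is an end of a segment of $T_u$. This is impossible, so $\beta(u)\le v(p(u))$, which proves the claim.

The same argument applies to $\alpha$. The trapezoids in a component of the complement of $K$ therefore form a connected Hausdorff one-manifold with local coordinate $u\in\RR$, that is, an interval. So $(u,v,w)$ maps the component homeomorphically onto a cylindrical cell.
\end{proof}

\begin{proposition}\label{prop:structure}
Suppose that $\kappa$ is finite, and let $m=J^3k^3+\kappa$. Then $K$ is part of a cell structure $(K,L)$ on $\RR\PP^3$ of size $O(m)$, with $\Gamma\subseteq L$. Each arc in $S_2$ has $O(1)$ pages. On the components of $S_2$ where $b$ does not vanish, $L$ can be divided into $O(m)$ arcs on each of which $t$ is strictly monotone or constant.
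\end{proposition}
\begin{proof}
Let $Q$ be the set of edge points that are vertices, lie in $H$, or belong to an adjacent coincidence. Then $|Q|=O(m)$. The function $u$ is monotone on each component of $\Gamma\setminus Q$, so these components are open arcs. There are $|Q|-\chi(\Gamma)=O(m)$ of them.

\emph{Curtains.} Let $\gamma$ be one of these arcs. By the choice of $Q$, a segment starting on $\gamma$ does not lie in a cut and does not end on $\Gamma$. These segments therefore sweep out at most four open discs, called \emph{curtains}. The far ends of the segments of a curtain are a single base point or trace an arc in $\Sigma\setminus\Gamma$, called a \emph{shadow}. At each end of $\gamma$, the segments converge to a point or to a chain of segments with ends in $Q$. By general position, the chain has at most two segments.

Two shadows that meet at a point come from the same point of $\Gamma$, since their sources would otherwise form an adjacent coincidence of type 1. In that case, the two shadows coincide. Likewise, a shadow contains no end of a segment that starts in $Q$. A shadow does not meet the frontier of a cut, since its source would then lie in $H$ or in an adjacent coincidence of type 2.

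\emph{Cuts.} Let $p$ be a vertex, and let $\kappa_p$ be the number of adjacent coincidences $(p,p')$. In the slice of $p$, each component of $\Sigma\setminus\Gamma$ is an arc on which $v$ is strictly monotone. It is either disjoint from the frontier of a given cut or contained in it. In the latter case, at least one of its ends is a regular edge point or an axis point, and this end forms an adjacent coincidence with $p$. So there are $O(\kappa_p)$ such \emph{frontier arcs}.

A segment starting at $p$ ends on a frontier arc, at its only point with $v=v(p)$, or at a base point that forms an adjacent coincidence with $p$. So there are $O(\kappa_p)$ such segments. For the same reason, the frontiers of the cuts at $p$ contain $O(\kappa_p)$ of the arcs into which the axis points divide $O$. In $H$, every frontier arc has an end in $\Gamma\cap H$ or at an axis point, so there are $O(m)$ of them.

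\emph{Size.} Let $L$ be the union of $\Gamma$, $O$, the shadows, the frontier arcs, and the closures of the segments that start in $Q$. The nodes are the points of $Q$, the axis points, and the ends of these segments. We have shown that there are $O(m)$ nodes and arcs. Each sheet, curtain or cut that is incident to an arc is incident to it along its whole length.

The sheets contribute at most four pages to each arc. Each curtain contributes at most six pages in total. The cuts contribute at most two pages to each arc outside $O$, and $O(m)$ pages to $O$. So there are $O(m)$ pages, and an arc in $S_2$ has $O(1)$ of them. The components of $K\setminus L$ outside $\Sigma$ are curtains and trapezoids. They are discs, and each contains a page. The remaining components are obtained by removing graphs of total size $O(m)$ from the sheets. Hence the Betti numbers of $K\setminus L$ sum to $O(m)$.

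\emph{Monotonicity.} A critical point of $t$ on a shadow in $S_2$ gives an adjacent coincidence of type 4. A critical point on a frontier arc in $S_2\setminus H$ gives one of type 2. The rest of $L\cap S_2$ lies on $O(J)$ curves $\{q_2=\varphi=0\}$ with $\deg\varphi=O(k)$. The sign of $dq_2\wedge d\varphi\wedge\xi$ divides each of these curves into $O(k^3)$ pieces.
\end{proof}

\section{Complexity Analysis}\label{sec:complexity}

We now choose the forms $g_i$ and $h_j$ so that $\kappa$ is small. Let $V$ be the space of forms of degree $k$, and let $N=\dim V=\binom{k+3}{3}$. We use the same letter for its complexification. Let $\Phi:\PP^3\to\PP(V^*)$ be the Veronese embedding.

A real inner product on $V$ determines two things. It gives a distance on $\CC\PP^3$, namely the angle $\dist(p,p')\in[0,\pi/2]$ between the lines $\Phi(p)$ and $\Phi(p')$. It also gives a standard Gaussian distribution on $\Sym^8V$, and, by multiplication, a nondegenerate Gaussian distribution on forms of degree $8k$. We draw all $g_i$ and $h_j$ independently from this distribution. General position then holds almost surely.

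\subsection{Varieties of jets}

A coincidence involves at most five walls. Fix five walls, and let $G\in(\Sym^8V)^9$ consist of their equations and $g_0,\dots,g_3$. Let $\cJ\to\CC\PP^3$ be the bundle of $3$-jets of such tuples. Its rank is $e+1$, where $e=179$.

In the part of $\cJ$ where $g_0\ne0$, let $\mathsf E$ and $\mathsf V$ be the sets given by the algebraic conditions for an edge point and for a vertex. Let $\mathsf T$ be the set of jets over $S_2$ for which $du\wedge\xi$ vanishes on $S_2$. Let $\mathsf O\subseteq\cJ$ be the set given by the conditions for an axis point. The codimensions of $\mathsf E,\mathsf V,\mathsf T,\mathsf O$ are $2,3,2,3$. A subscript $1$ adds the condition $u=0$, and a subscript $2$ adds $u=v=0$.

For every coincidence, there is a rotation of $(g_0,g_1,g_2)$, taken from a fixed family of dimension $\rho$, after which the jets of $G$ at the two points lie in the following sets.
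\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
Type&Jet at $p$&Jet at $p'$&Codimensions&$\rho$\\\hline
1&$\mathsf E_2$&$\mathsf E_2$&$4,\ 4$&2\\\hline
2&$\mathsf V_1$&$\mathsf E_1\cup\mathsf T_1$&$4,\ 3$&1\\\hline
3&$\mathsf V$&$\mathsf O$&$3,\ 3$&0\\\hline
4&$\mathsf V_2$&$\mathsf T_2$&$5,\ 4$&3\\\hline
\end{tabular}
\end{center}
Indeed, rotations do not change $\Sigma$ or $\Gamma$. For type 1, we move $\pi(p)$ to $[1:0:0]$. For type 2, we rotate only $(g_0,g_1)$, which preserves the slices and the vertices. For type 4, we move $\pi(p)$ to $[1:0:0]$ and the tangent line of $\pi(\Gamma)$ to $\{u=0\}$. Then $u$ is not a coordinate on $\Gamma$ at $p$, so $p$ becomes a vertex. In each row, the codimensions sum to $6+\rho$.

Each set in the table is a cone. Let $Y\subseteq\PP(\cJ)$ be the union of those components of its projectivized closure that have exactly the listed codimension. Smaller components almost surely contribute no coincidences. For $y=(p,[j])\in Y$, let $E_y\subseteq(\Sym^8V^*)^9$ be the $e$-dimensional space of linear functionals on $\cJ_p$ that vanish on $j$. Thus $G\perp E_y$ exactly when the jet of $G$ at $p$ is a multiple of $j$. We embed $Y$ by
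$$y\longmapsto\Phi(p)\otimes{\textstyle\bigwedge^e}E_y\ \in\ \PP(R),\qquad R=V^*\otimes{\textstyle\bigwedge^e}\big((\Sym^8V^*)^9\big).$$
The Fubini--Study form $\Omega$ is the sum of the forms of the two factors. Let $\mu$ be the measure on $\CC\PP^3$ obtained by pushing forward $\Omega^{\dim Y}$ and summing over the varieties $Y$ of the table.

These varieties have only finitely many local models. The sets $\mathsf E,\mathsf V,\mathsf O$ are given by fixed formulas in coordinates in which the $S_i$ are coordinate planes. The set $\mathsf T$ is given by a fixed formula in coordinates in which $S_2$ is a plane and $\xi|_{S_2}$ is a unit times $dz_1$, $d(z_1^2+z_2^2)$ or $z_2dz_1-z_1dz_2$. Such coordinates depend holomorphically on $\bq$. Hence each $Y$ moves in a locally trivial algebraic family over the good tuples, and its Chow point depends algebraically on $\bq$.

\subsection{Choice of the inner product}

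We want an inner product for which $\mu$ is spread out. We first find one complex tuple for which the unitarily invariant Bombieri inner product works.

\begin{lemma}\label{lem:donaldson}
For every large $k$, there is a good complex tuple such that, for the Bombieri inner product, every ball of radius $k^{-1/2}$ in the standard metric of $\CC\PP^3$ has $\mu$-measure at most $C$.
\end{lemma}
\begin{proof}
A tuple is good exactly when its $2$-jets avoid a certain closed algebraic set $\mathcal B$. This set has codimension $4$: a failure of transversality among $i$ surfaces imposes $i+(4-i)$ conditions, and a degenerate zero of $\xi|_{S_2}$ imposes $1+2+1$.

Take a maximal $k^{-1/2}$-separated set in $\CC\PP^3$. At each of its points, let $z$ denote unitary affine coordinates multiplied by $\sqrt k$. The monomials $z^\alpha$ with $|\alpha|\le2$ define forms of degree $k$, whose pointwise norms at distance $rk^{-1/2}$ are at most $Ce^{-cr^2}$. Let each entry of $\bq$ be a combination of all these forms, with independent coefficients uniform in the unit disc. In every chart, the entries are bounded by $C$ on $|z|\le3$.

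Fix a small $\eta>0$. In one chart, discard the terms centered at distance more than $C\sqrt{\log(1/\eta)}\,k^{-1/2}$. This changes the jets on $|z|\le2$ by less than $\eta$. The truncated jet at a given point has bounded density, so it is within $C\eta$ of $\mathcal B$ with probability $O(\eta^8)$. Using an $\eta$-net of $O(\eta^{-6})$ points, we see that it comes within $2\eta$ of $\mathcal B$ somewhere on $|z|\le2$ with probability $O(\eta^2)$. This event shares coefficients with those of only $O(\log^3(1/\eta))$ other charts. For a small absolute $\eta$, the Lov\'asz local lemma gives a tuple whose jets stay at distance $\eta$ from $\mathcal B$ in every chart.

The resulting local tuples, over all charts and all $k$, form a normal family whose limits avoid $\mathcal B$. So the coordinates giving the local models of $Y$ can be taken with uniform size and distortion. Also, $\Phi$ and $\Phi^8$ have kernels $(1+\langle z,z'\rangle/k)^k$ and $(1+\langle z,z'\rangle/k)^{8k}$. These converge to exponential kernels, for which the Gram matrices of derivatives are positive definite. Hence $\Omega$ is uniformly bounded in the local models.
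\end{proof}

\begin{proposition}\label{prop:balanced}
For every large $k$, there is a nonempty Zariski open set of good tuples with the following property. For each real tuple in this set, there is a real inner product on $V$ such that $\mu(\CC\PP^3)\le Ck^3$ and
$$\mu\{p':\dist(p,p')\le1\}\le C\qquad\text{for all }p\in\CC\PP^3.$$
\end{proposition}
\begin{proof}
For a Hermitian operator $A$ on $V^*$, let $A_R$ be the induced derivation on $R$. Define a Hermitian operator $\mathsf M$ by
$$\tr(A\mathsf M)=\sum_Y(\dim Y+1)\int_Y\langle A_Ry,y\rangle\,\Omega^{\dim Y}.$$
If $A\ge0$, then $A_R\ge A\otimes1$. Taking $A$ to be the projection onto $\Phi(p)$, we find that
$$\int\cos^2\dist(p,p')\,d\mu(p')\le\|\mathsf M\|.$$
Also, $\mu(\CC\PP^3)\le\tr\mathsf M$. So it is enough to find an inner product with $\|\mathsf M\|\le C$. Note that $\tr\mathsf M$ depends only on the dimensions and degrees of the $Y$, and therefore not on $\bq$ or on the inner product.

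\emph{The special tuple.} Consider the tuple of Lemma~\ref{lem:donaldson} with the Bombieri product. Let $A$ be the rank-one projection given by a unit form $\varphi\in V$. Let $T_p\subseteq V^*$ be the span of the derivatives of $\Phi$ at $p$ of order at most $3$. Since $E_y\subseteq(\Sym^8T_p)^9$, the number $\langle A_Ry,y\rangle$ is at most $C$ times the squared norm of $\varphi|_{T_p}$. By Cauchy's estimates in the rescaled chart at $p$, this is at most $Ck^3$ times the integral of $|\varphi|^2$ over the standard ball of radius $k^{-1/2}$ about $p$. The integral of $|\varphi|^2$ over $\CC\PP^3$ is $1/N$. Lemma~\ref{lem:donaldson} and Fubini's theorem now give $\|\mathsf M\|\le\lambda$ for an absolute integer $\lambda$. In particular, $\tr\mathsf M\le\lambda N$ for every good tuple.

\emph{Generic tuples.} Let $c_\bq$ be the tensor product of the Chow forms of the $Y$. Write $g\in\mathrm{SL}(V^*)$ as a unitary operator times $e^A$, and let $\alpha\ge0$ be the largest eigenvalue of the traceless Hermitian operator $A$. For the special tuple, Lemma~\ref{lem:chow} gives
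$$\log\|gc_\bq\|-\log\|c_\bq\|\ge\tr(A\mathsf M)=\alpha\tr\mathsf M-\tr\big((\alpha-A)\mathsf M\big)\ge-\lambda N\alpha .$$
Hence the function
$$\mathcal F(g)=\log\|gc_\bq\|+\lambda N\log\|g\|_{\mathrm{HS}}$$
is bounded below. This says that the vector $c_\bq\otimes\mathrm{Id}^{\otimes\lambda N}$ is semistable, where $\mathrm{SL}(V^*)$ acts on endomorphisms by left multiplication. Semistability is a Zariski open condition. So $\mathcal F$ is bounded below for all $\bq$ in a nonempty Zariski open set.

\emph{Real tuples.} Let $\bq$ be a real tuple in this set. Since $\mathcal F$ is bounded below on $\mathrm{SL}_N(\RR)$, its gradient has norm at most $1$ at some real $g$. Use the inner product pulled back by $g$. The operator $\mathsf M$ is then real, because each $Y$ is invariant under conjugation. By Lemma~\ref{lem:chow}, the gradient is the traceless part of $\mathsf M+\lambda N\mathsf P$, where $\mathsf P\ge0$ has trace $1$. Therefore $\|\mathsf M\|\le(\tr\mathsf M+\lambda N)/N+1\le2\lambda+1$.
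\end{proof}

\subsection{Counting coincidences}

Fix a real tuple and an inner product as in Proposition~\ref{prop:balanced}. For $y$ over $p$ and $y'$ over $p'$, let $\sigma(y,y')$ be the wedge product of unit Pl\"ucker vectors of $E_y$ and $E_{y'}$.

\begin{lemma}\label{lem:angle}
We have $\|\sigma\|\le1$. If $p\ne p'$, then $\sigma\ne0$. If $\dist(p,p')\ge1/2$, then $\|\sigma\|\ge c$.
\end{lemma}
\begin{proof}
A derivative of $\Phi^8$ of order at most $3$ lies in $\Phi(p)^5\Sym^3V^*$. For $p\ne p'$, this space meets $\Phi(p')^5\Sym^3V^*$ only in $0$, by unique factorization. Let $W$ be the span of $\Phi(p)$ and $\Phi(p')$. Both spaces respect the orthogonal decomposition
$$\Sym^8V^*=\bigoplus_i\Sym^{8-i}W\otimes\Sym^iW^\perp,$$
and in each summand they restrict only the first factor. The angle between them can thus be computed in the plane $W$. By compactness, it is at least $c$ when $\dist(p,p')\ge1/2$.
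\end{proof}

\begin{lemma}\label{lem:count}
For five fixed walls, the expected number of coincidences is $O(k^6)$. The expected number with $\dist(p,p')\le1/2$ is $O(k^3)$.
\end{lemma}
\begin{proof}
We prove the second bound. Let $Y$ and $Y'$ be the varieties in a row of the table, and let $n=\dim Y+\dim Y'$. Since the codimensions sum to $6+\rho$, we have $n+\rho=2e$. Let $Z$ be the set of smooth real points of $Y\times Y'$ with $0<\dist(p,p')\le1/2$. Almost surely, each coincidence that we are counting gives a point $(y,y')\in Z$ and a rotation such that the rotated tuple $G$ is orthogonal to the $2e$-dimensional space $E_y+E_{y'}$.

Rotations move this space with bounded speed. By the first part of Lemma~\ref{lem:rice}, the expected number of coincidences is therefore at most $C\vol(\sigma|_Z)$. By the second part, this is at most $C$ times the expected number of nondegenerate solutions in $Z$ of
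$$\langle\zeta_1,\sigma\rangle=\dots=\langle\zeta_n,\sigma\rangle=0,$$
where the $\zeta_i$ are \emph{independent} real Gaussian vectors.

We count complex solutions, one equation at a time. Let $Z_0=Y\times Y'$, and let $Z_i$ be the divisor of $\langle\zeta_i,\sigma\rangle$ on $Z_{i-1}$. At every stage, we discard the components on which $\sigma$ vanishes identically. Almost surely, $Z_i$ is an effective cycle of dimension $n-i$, and $Z_n$ contains all the solutions above. Let $\Theta=\Omega+\Omega'$. Fix radii $1=r_0>\dots>r_n=1/2$, and put
$$m_i=\int_{Z_i\cap\{\dist(p,p')\le r_i\}}\Theta^{n-i}.$$

Let $\theta$ be a smooth function of $\cos^2\dist(p,p')$ with values in $[0,1]$, equal to $1$ at distance at most $r_i$ and to $0$ at distance at least $r_{i-1}$. Then $-C\Theta\le dd^c\theta\le C\Theta$. The constant does not depend on $N$, because two points of $\PP(V^*)$ with a tangent vector at each lie in a linear $\PP^3$. The function $\langle\zeta_i,\sigma\rangle$ represents a holomorphic section of a line bundle whose curvature is at most $\Theta$. The Poincar\'e--Lelong formula gives
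$$m_i\le\int_{Z_{i-1}}\theta\,\Theta^{n-i+1}+\int_{Z_{i-1}}\log|\langle\zeta_i,\sigma\rangle|\;dd^c\theta\wedge\Theta^{n-i}.$$
The form $dd^c\theta$ is supported where $\dist(p,p')\ge1/2$. There, $c\le\|\sigma\|\le1$ by Lemma~\ref{lem:angle}, so $\big|\log|\langle\zeta_i,\sigma\rangle|\big|$ has mean at most $C$. Since $\zeta_i$ is independent of $Z_{i-1}$, we get $\mathbb E\,m_i\le C\,\mathbb E\,m_{i-1}$. As $n$ is bounded, Proposition~\ref{prop:balanced} gives
$$\mathbb E\,m_n\le Cm_0\le C\,(\mu\times\mu)\{\dist\le1\}\le Ck^3.$$
For the first bound, take $\theta=1$ and use $\mu(\CC\PP^3)^2\le Ck^6$.
\end{proof}

\begin{proposition}\label{prop:kappa}
For every real tuple in the open set of Proposition~\ref{prop:balanced}, there are forms $g_i,h_j$ in general position with $J=O(\log k)$ and $\kappa=O(k^3\log^5k)$.
\end{proposition}
\begin{proof}
Summing Lemma~\ref{lem:count} over all sets of five walls, we expect $O(J^5k^3)$ coincidences at distance at most $1/2$.

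Consider a coincidence at a larger distance, defined by five given walls. The other $J-5$ forms $h_j$ are independent of it. Each has opposite signs at $p$ and $p'$ with probability at least $1/(2\pi)$, because the angle between $\Phi(p)^8$ and $\Phi(p')^8$ is at least $1/2$. If the coincidence is adjacent, then $p$ and $p'$ are joined by a path that meets $\Sigma$ in at most three points. So at most nine of these forms have opposite signs at $p$ and $p'$. The expected number of adjacent coincidences at distance more than $1/2$ is therefore at most
$$CJ^5k^6\cdot J^9\left(1-\tfrac1{2\pi}\right)^{J-14}.$$
This is less than $1$ for a suitable $J=O(\log k)$. Hence $\mathbb E\,\kappa=O(k^3\log^5k)$.
\end{proof}

\section{Triangulating arbitrary surfaces}\label{sec:singular}

Let $f$ be as in Section~\ref{sec:polar}, of degree $O(d)$, and suppose that its real zero set $S$ is compact. Let $\Lambda\subseteq S$ be the real zero set of
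$$\delta=f^2+f_x^2+f_y^2+f_z^2,$$
and let $\Lambda_0=\Lambda\cap\Pi$. By Lemma~\ref{lem:equising}, $\Lambda\setminus\Lambda_0$ consists of open arcs on which $x$ is monotone. Along such an arc $\ell$, the set $S$ is a product of the arc with a star. Let $s_\ell\ge0$ be the number of rays of this star.

\subsection{The tube around the singular curve}

\begin{lemma}\label{lem:incidences}
We have $|\Lambda_0|+\sum_\ell(1+s_\ell)=O(d^3)$.
\end{lemma}
\begin{proof}
For $p\in\Lambda_0$, let $i_p$ be the intersection multiplicity of $\Pi$ and $\cV(f)$ at $p$. By B\'ezout's theorem, $|\Lambda_0|\le\sum i_p=O(d^3)$. The number of arcs is $|\Lambda_0|-\chi(\Lambda)=O(d^3)$.

The multiplicity of $f$ at $p$ is at most $i_p$. Since $df=f_x\,dx$ on $\Pi$, the function $x-x(p)$ vanishes on each branch of $\Pi$ at $p$ to an order no higher than $f$ does. So a plane $x=\text{const}$ close to $p$ contains at most $i_p$ points of $\Pi$ near $p$.

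Take a small real disc about $p$ in the plane $x=x(p)$, and translate it slightly in the $x$-direction. The set $S$ cuts the translated disc in a planar graph. This graph has at most $2i_p$ ends on the boundary circle, by the bound on the multiplicity. It has at most $i_p$ bounded faces, since each contains an extremum of $f$ and hence a point of $\Pi$. Its singular points lie on the arcs $\ell$ that leave $p$ on this side, and they have degrees $s_\ell$. Euler's formula gives $\sum(s_\ell-2)\le4i_p$ for these arcs. Now sum over all $p$ and both sides.
\end{proof}

Let $B$ be a closed ball with $S$ in its interior. Choose a point $p_\ell$ on every arc. For small $\varepsilon>0$, let $U=B\cap\{\delta\le\varepsilon\}$ and $F=\partial U$. Let $\Delta_\ell$ be the component of $U\cap\{x=x(p_\ell)\}$ that contains $p_\ell$. We call $\gamma_\ell=\partial\Delta_\ell$ a \emph{meridian}.

\begin{lemma}\label{lem:tube}
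For all small $\varepsilon$, the surface $F$ is smooth and transverse to $S$. Each $\gamma_\ell$ is a regular level circle of $x|_F$ that crosses $S$ transversally in $s_\ell$ points. If a triangulation of $F$ has $m$ triangles and contains $S\cap F$ and the meridians as subcomplexes, then it extends to a triangulation of $U$ with $O(m)$ tetrahedra in which $S\cap U$, $\Lambda$ and $\Lambda_0$ are subcomplexes.
\end{lemma}
\begin{proof}
The transversality claims hold because $\delta$ has finitely many critical values on each of the smooth semialgebraic sets involved. Triangulate $B$ so that $\delta$ is linear on simplices and $S$, $\Lambda$, $\Lambda_0$ and the planes $x=x(p_\ell)$ are subcomplexes \cite{Sh}. For small $\varepsilon$, the set $U$ is a regular neighborhood of $\Lambda$ compatible with all of these. In particular, $\Delta_\ell$ is a disc, and $S\cap\Delta_\ell$ is a cone from $p_\ell$ over $s_\ell$ points.

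The discs divide $U$ into one piece for each $p\in\Lambda_0$. This piece is a regular neighborhood of $p$ together with its incident half-arcs. Since $S$ is a product along the arcs, the piece is obtained from a cone neighborhood of $p$ by attaching collars to discs in its boundary. Thus it is itself a cone from $p$ over its boundary, compatibly with $S$ and $\Lambda$. We triangulate each disc by coning from $p_\ell$, and then each piece by coning from $p$.
\end{proof}

\subsection{Inserting the meridians}

Sections~\ref{sec:subdivision} and~\ref{sec:complexity} provide a small subdivision of the outside of $U$, but its trace on $F$ need not contain the meridians. We cannot simply overlay them, since one edge may cross many meridians. Instead, we remove the edges gradually. The \emph{size} of a graph is its number of vertices and edges.

\begin{lemma}\label{lem:sort}
Let $t$ be a semialgebraic Morse function on a closed surface $F$. Let $L\subseteq F$ be a semialgebraic graph whose vertices include the critical points, such that $t$ is strictly monotone or constant on each edge. Let $L'$ be a subgraph, and let $\gamma_\ell$ be finitely many disjoint regular level circles. Suppose that the size of $L$, the number of circles, and $\sum|\gamma_\ell\cap L'|$ are at most $m$, where $m\ge2$. Then there are graphs $D_1,\dots,D_r$ on $F$ such that
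\begin{enumerate}
\item every $D_i$ contains $L'$ and divides $F$ into open discs,
\item $D_1$ contains $L$, and $D_r$ contains all the $\gamma_\ell$, and
\item the sizes of the overlays $D_i\cup D_{i+1}$ sum to $O(m\log m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The level circles that miss $L$ sweep out $O(m)$ open annuli. Add to $L$ a monotone edge across each of them.

Next, the level circles without critical points form $O(m)$ maximal annuli. In each one, choose a minimal family of monotone edges, clipped to the annulus, that meets all of its level circles. By minimality, this family meets each level circle at most twice, and the clipping needs at most two new vertices. Call these edges and the edges of $L'$ \emph{permanent}. Make every point where some $\gamma_\ell$ meets a permanent edge into a vertex. The resulting graph $L_1$ has size $O(m)$.

Form $L_{i+1}$ from $L_i$ by deleting each edge that is not permanent with probability $1/2$, independently, while keeping all vertices. From every vertex, follow the level set of $t$ in each of its at most four directions until it reaches a vertex or a strictly monotone edge of $L_i$. Let $D_i$ be the union of $L_i$ and these \emph{rays}.

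Because of the permanent edges, $F\setminus D_i$ contains no level circle. It is thus foliated by open level intervals. Each interval ends at interior points of monotone edges, and so varies continuously with $t$. Hence every component of $F\setminus D_i$ is an open disc.

The graph $D_i\cup D_{i+1}$ is the union of $L_i$ and the rays of $D_{i+1}$. A ray meets each monotone edge at most once and stops at the first surviving edge. So it crosses $O(1)$ edges of $L_i$ in expectation, and the overlay has expected size $O(m)$. For a suitable $r=O(\log m)$, only permanent edges remain in $L_r$ with probability at least $3/4$. In that case, the rays of $D_r$ cover every $\gamma_\ell$. Markov's inequality completes the proof.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $f_1,\dots,f_s\in\RR[x,y,z]$ be nonzero polynomials whose degrees sum to $d\ge2$. There is a triangulation of $\RR^3\cup\{\infty\}$ with $O(d^3\log^6d)$ tetrahedra, with $\infty$ as a vertex, such that every $f_i$ has constant sign on every other open simplex.
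\end{theorem}
\begin{proof}
\emph{Reduction to one compact surface.} Move the origin to a point where no $f_i$ vanishes, and apply the inversion $p\mapsto p/|p|^2$. This replaces $f_i$ by $|p|^{2\deg f_i}f_i(p/|p|^2)$, which has the same signs and a compact zero set. Let $f$ be the squarefree part of the product of $|p|^2$ and these polynomials. Then $\deg f\le2d+2$. Choose generic coordinates and use the notation above. The origin lies in $\Lambda_0$, since the component $\{|p|^2=0\}$ of $\cV(f)$ has no other real point.

Each factor of $f$ vanishes identically or nowhere on each component of $S\setminus\Lambda$. By Lemma~\ref{lem:equising}, the same holds on each arc of $\Lambda\setminus\Lambda_0$. So it suffices to triangulate the three-sphere with $S$, $\Lambda$ and $\Lambda_0$ as subcomplexes.

\emph{The outside of the tube.} Let $X=B\cap\{\delta\ge\varepsilon\}$. On the compact set $X$, the surfaces $S$, $F$ and $\partial B$ are smooth and transverse. Homogenize $f$, $\delta-\varepsilon$, the equation of $\partial B$, $x$ and $1$ to a common large degree $k=O(d)$. Perturb them slightly to a real tuple $(q_1,q_2,q_3,a,b)$ in the open set of Proposition~\ref{prop:balanced}. By transversality and Lemma~\ref{lem:tube}, a small isotopy carries $X$, $S\cap X$ and the meridians to the corresponding sets for the new tuple. We keep their names. Now $F$ is a union of components of $S_2$ on which $b\neq0$, the function $t=a/b$ is Morse on $F$, and the meridians are regular level circles of $t$.

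Let $m=d^3\log^5d$. Propositions~\ref{prop:kappa} and~\ref{prop:structure} give a cell structure on $\RR\PP^3$ of size $O(m)$. It restricts to a cell structure on $X$ with $S\cap X\subseteq K$. The graph $L\cap F$ contains $L'=S\cap F$ and consists of $O(m)$ arcs on which $t$ is strictly monotone or constant. We add the $O(k^3)$ critical points of $t|_F$ as vertices.

\emph{The collar.} By Lemmas~\ref{lem:incidences} and~\ref{lem:tube}, there are $O(d^3)$ meridians, and they meet $L'$ in $O(d^3)$ points. Let $D_1,\dots,D_r$ be given by Lemma~\ref{lem:sort}. Attach $F\times[0,r]$ to $X$ along $F\times\{0\}$. Add to $K$ the sets $F\times\{i\}$ and $D_i\times[i-1,i]$. Add to $L$ the graphs $D_i\times\{i-1,i\}$ and the vertical intervals over the vertices of each $D_i$. The new three-dimensional cells are products of open discs and intervals. Each old arc in $F$ has $O(1)$ pages, so the new cell structure has size $O(m\log m)$. We triangulate it by Lemma~\ref{lem:cells}.

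Absorbing the collar gives a homeomorphism onto $X$ that takes $(S\cap X)\cup(L'\times[0,r])$ to $S\cap X$ and takes $F\times\{r\}$ to $F$ by the identity. We obtain a triangulation of $X$ with $O(d^3\log^6d)$ tetrahedra in which $S\cap X$ and all meridians are subcomplexes.

\emph{Filling in.} Undo the small isotopy and extend the triangulation over $U$ by Lemma~\ref{lem:tube}. Finally, cone $\partial B$ from the point at infinity. Both steps multiply the number of tetrahedra by at most a constant.
\end{proof}

\section{Examples}\label{sec:examples}

The first two examples show that the exponent in Theorem~\ref{thm:main} cannot be lowered.

\begin{example}
An arrangement of $d$ generic planes has $\binom d3$ triple points, and each is a vertex of any simultaneous triangulation. A single smooth surface can be as complicated. Let $\varphi(x)=\prod_{j=1}^n(x-j)$. For small $\varepsilon>0$, the surface $\varphi(x)^2+\varphi(y)^2+\varphi(z)^2=\varepsilon$ has degree $2n$ and $n^3$ components.
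\end{example}

\begin{example}\label{ex:line}
Let $\lambda_1,\dots,\lambda_n$ be generic affine functions of $x$, and consider the quadrics $z=\lambda_i(x)y$, of total degree $2n$. All of them contain the $x$-axis. Two of them also share a second line, which meets the axis where $\lambda_i=\lambda_j$. So the axis contains $\binom n2$ vertices of any simultaneous triangulation, and each edge on the axis lies in at least $2n$ triangles. This one line forces $\Omega(n^3)$ triangles, so Lemma~\ref{lem:incidences} is sharp. A polynomial of degree less than $\binom n2$ that vanishes at these vertices vanishes on the whole axis. This is why the meridians are inserted by Lemma~\ref{lem:sort} rather than by one more algebraic surface.
\end{example}

\begin{example}
Let a link in $\RR^3$ be the common real zero set of any number of polynomials of degree at most $d$. Applying Theorem~\ref{thm:main} to the sum of their squares places the link in the one-skeleton of a triangulation of the three-sphere with $O(d^3\log^6d)$ tetrahedra.
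\end{example}

\end{document}
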